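\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\vip}{\vskip.2cm}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\indiq}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\MP}{\mathrm{MP}}
\DeclareMathOperator{\sg}{sign}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The Engelbert--Schmidt problem for stable-driven SDEs]
{The Engelbert--Schmidt problem for stochastic differential equations driven by stable L\'evy processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

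\begin{abstract}
We give necessary and sufficient conditions for weak existence and for well-posedness in law of the equation $dX_t=\sigma(X_{t-})dZ_t$. Here $Z$ is any strictly stable process on the line with non-monotone paths, and $\sigma$ is any Borel function with at most linear growth. The known criteria rest on a time change of $Z$, which is not available when $Z$ is skewed and $\sigma$ changes sign. The classical condition on $|\sigma|^{-\alpha}$ is then incorrect: it has to be weighted by the exponential of a Hilbert transform of $\sg\sigma$. The main step is a closed formula for the Green function, in every bounded interval, of a stable-like process whose skewness is an arbitrary measurable function of the position.
\end{abstract}

\maketitle

\section{Introduction and results}

Fix $\alpha\in(0,2)$ and a real L\'evy process $(Z_t)_{t\geq0}$ such that
\begin{align}\label{stable}
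\E[e^{i\xi Z_t}]=\exp\big(-t|\xi|^\alpha e^{-i\vp_0\sg\xi}\big),\qquad \vp_0=\pi\alpha(\rho-1/2).
\end{align}
Up to a multiplicative constant, every strictly stable process of order $\alpha$ has this form, with $\rho=\PP(Z_1>0)$, see Sato \cite{sa}. The parameter $\rho$ ranges over $[0,1]$ if $\alpha\leq1$ and over $[1-1/\alpha,1/\alpha]$ if $\alpha>1$, and $Z$ is symmetric when $\rho=1/2$. We always assume that $0<\rho<1$, which only excludes the processes with monotone paths. Given a Borel function $\sigma:\rr\to\rr$ with at most linear growth, we study the S.D.E.
\begin{align}\label{sde}
X_t=x+\int_0^t\sigma(X_{s-})dZ_s.
\end{align}
We determine exactly for which $\sigma$ it has weak solutions, and for which $\sigma$ their law is unique. The closest earlier results are the following.

\vip

$\bullet$ For Brownian motion the problem was solved by Engelbert-Schmidt \cite{es}. Let $N$ be the zero set of $\sigma$ and $I$ the set of points near which $\sigma^{-2}$ is not integrable. There is a solution from every point if and only if $I\subset N$, and a unique one if and only if $I=N$.

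$\bullet$ Zanzotto \cite{z} extended this criterion to $\alpha\in(1,2)$, with $|\sigma|^{-\alpha}$ in place of $\sigma^{-2}$. Baguley-D\"oring-Kyprianou \cite{bdk} treated the symmetric case with $\alpha\in(0,1)$, where the integral test involves thin sets. Both works write $X$ as a time change of $Z$.

$\bullet$ Perturbation methods give uniqueness in law for non-degenerate stable-like operators with continuous coefficients, see Bass-Tang \cite{bt}, Chen-Zhang \cite{cz} and the references there.

$\bullet$ For $\alpha\in(1,2)$ and $Z$ symmetric, Komatsu \cite{k} proved pathwise uniqueness when $\sigma$ is $1/\alpha$-H\"older. For skewed $Z$, Li-Mytnik \cite{lm} and Fournier \cite{f} found sufficient conditions involving the monotonicity of $\sigma$. In \cite{f}, which is our starting point, the H\"older index is a function of $\alpha$ and of the skewness.

\vip

A solution is a time change of a copy of $Z$ when $Z$ is symmetric or when $\sigma\geq0$. If $Z$ is skewed and $\sigma$ changes sign, the skewness of $X$ depends on its position, and no time change removes this dependence. As far as we know, uniqueness in law was open in this situation even for Borel functions $\sigma$ with values in $\{-1,1\}$.

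\subsection{Preliminaries}
It is convenient to allow any position-dependent skewness. We fix a number $\gamma$ and two Borel functions $q:\rr\to[0,\infty)$ and $\vp:\rr\to\rr$ such that
\begin{align}\label{hyp}
0<\gamma<\min(1,\alpha),\quad \gamma\leq2-\alpha,\quad |\vp|\leq\frac{\pi\gamma}2,\quad \sup_{x\in\rr}\frac{q(x)}{(1+|x|)^\alpha}<\infty.
\end{align}
Unless otherwise stated, constants depend only on $\alpha$ and $\gamma$, and $A\asymp B$ means that $cB\leq A\leq CB$. Complex powers are taken with the principal branch.

For $u$ real, continuous and compactly supported, and $z\in\cc_+=\{\im z>0\}$, set
\begin{align}\label{D}
\cD u(z)=\frac1\pi\int_0^\infty\xi^\alpha\hat u(\xi)e^{i\xi z}d\xi
=\frac{\Gamma(1+\alpha)}\pi\int_\rr\frac{u(y)\,dy}{(-i(z-y))^{1+\alpha}},
\end{align}
where $\hat u(\xi)=\int u(y)e^{-i\xi y}dy$. If $u\in C_c^\infty(\rr)$, then $\cD u$ is continuous up to $\rr$ and is $O(|z|^{-1-\alpha})$ at infinity. We put
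\begin{align}\label{L}
L_\vp u(x)=-\re\big(e^{-i\vp(x)}\cD u(x)\big).
\end{align}
This is the generator of the process (\ref{stable}), with $\vp_0$ replaced by $\vp(x)$. Its jump density is
\begin{align}\label{jumps}
\pi^{-1}\Gamma(1+\alpha)\sin\big(\pi\alpha/2\pm\vp(x)\big)|h|^{-1-\alpha}\qquad\hbox{for }\pm h>0,
\end{align}
and there is a drift $\sin\vp(x)$ when $\alpha=1$.

A c\`adl\`ag process $X$ \emph{solves} $\MP(q,\vp)$ if $u(X_t)-\int_0^t(qL_\vp u)(X_s)ds$ is a martingale for all $u\in C_c^\infty(\rr)$. By It\^o's formula and its converse (Kurtz \cite[Theorem 2.3]{ku}), the laws of the weak solutions to (\ref{sde}) are exactly the laws of the solutions to $\MP(q,\vp)$ started at $x$, for
\begin{align}\label{dico}
q=|\sigma|^\alpha,\qquad \vp=\vp_0\sg\sigma .
\end{align}
Here (\ref{hyp}) holds with $\gamma=\alpha|2\rho-1|$, or with any small $\gamma$ if $\rho=1/2$.

\subsection{The criterion}
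For $0<r\leq1$, consider the truncated Hilbert transform
$$
H_r\vp(x)=\frac1\pi\int_{r<|x-v|<1}\frac{\vp(v)}{x-v}dv .
$$
It converges a.e. as $r\to0$, to a limit $H\vp$. We define a weight, a \emph{speed measure} and, for $|x-y|\leq\ell\leq1$, a kernel:
\begin{align*}
w=e^{H\vp},\qquad m(dy)=\frac{w(y)}{q(y)}dy,\qquad
k_\ell(x,y)=\int_{|x-y|}^\ell r^{\alpha-2}e^{-H_r\vp(x)}dr .
\end{align*}
We write $k=k_1$. Our conventions are $1/0=\infty$ and $0\cdot\infty=0$, so that $m$ vanishes on Lebesgue-null sets. For a Borel set $A$ of diameter at most $1/2$, let $\capa(A)$ be the supremum of $\int_Ahw\,dy$ over the Borel functions $h$ such that
$$
0\leq h\leq1/q\qquad\hbox{and}\qquad\int_Ak(x,y)h(y)w(y)dy\leq1\quad\hbox{for all }x\in A.
$$
Finally, put $A_j(x)=\{y:2^{-j-1}<|y-x|\leq2^{-j}\}$, $\kappa_j(x)=k(x,x+2^{-j})$ and
\begin{align}\label{IN}
N=\{x: q(x)=0\},\qquad I=\Big\{x:\ \sum_{j\geq2}\kappa_j(x)\capa(A_j(x))=\infty\Big\}.
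\end{align}
Our main result is the following.

\begin{thm}\label{mr1}
Assume (\ref{hyp}).

(i) $\MP(q,\vp)$ has a solution from every starting point if and only if $I\subset N$.

(ii) It has a solution from every starting point, unique in law, if and only if $I=N$.

In particular these statements hold for (\ref{sde}), with $q$ and $\vp$ given by (\ref{dico}).
\end{thm}

In many cases the capacities can be eliminated.

\begin{prop}\label{test}
Assume (\ref{hyp}), fix $x\in\rr$ and consider the condition
\begin{align}\label{int}
\int_{x-\e}^{x+\e}k(x,y)m(dy)<\infty\quad\hbox{for some }\e\in(0,1/2].
\end{align}

(i) If (\ref{int}) holds, then $x\notin I$. This is the case if $1/q$ is bounded near $x$.

(ii) If $\gamma<\alpha-1$, then $x\notin I$ if and only if $m$ is finite on a neighborhood of $x$.

(iii) If $0<\sup_{A_j(x)}q\leq C_0\inf_{A_j(x)}q$ for some $C_0$ and all large $j$, then $x\notin I$ if and only if (\ref{int}) holds.
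\end{prop}

Thus (\ref{sde}) is well-posed in law for every Borel $\sigma$ that is locally bounded away from zero, whatever its signs. Point (ii) applies as soon as $\alpha|2\rho-1|<\alpha-1$, hence for every $\rho$ when $\alpha>3/2$. The Engelbert-Schmidt theorem then holds word for word, with $\sigma^{-2}$ replaced by
$$
|\sigma|^{-\alpha}\exp\big(\pi\alpha(\rho-1/2)\,H(\sg\sigma)\big).
$$
The simplest examples already show the effect of the weight.

\begin{cor}\label{power}
Let $\theta\in(0,1]$. For the three coefficients below, (\ref{sde}) has a weak solution from every point. It is well-posed in law exactly under the stated condition.
\vip
\begin{center}
\begin{tabular}{|c||c|}
\hline
$\sigma(x)$ & condition \\ \hline\hline
$|x|^\theta$ & $\theta\geq\min\{1,\,1/\alpha\}$ \\ \hline
$\sg(x)|x|^\theta$ & $\theta\geq\min\{1,\,1/\alpha+(2\rho-1)\}$ \\ \hline
$-\sg(x)|x|^\theta$ & $\theta\geq\min\{1,\,1/\alpha-(2\rho-1)\}$ \\ \hline
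\end{tabular}
\end{center}
\end{cor}

\subsection{The case of unit speed}
Theorem \ref{mr1} relies on the fact that $\MP(1,\vp)$ can be solved explicitly. For a bounded interval $J=(a,b)$ and $z\in\cc_+$, set
\begin{align}\label{EF}
E(z)=\exp\Big(\frac1\pi\int_a^b\frac{\vp(v)}{z-v}dv\Big),\qquad
F(z)=\big(-i(z-a)\big)^{\alpha/2}\big(-i(z-b)\big)^{\alpha/2}E(z).
\end{align}
These functions have non-tangential limits a.e. on $\rr$, which we denote by the same letters. For $x\in\rr$ and a.e. $y\in J$, put
\begin{align}\label{green}
G_J(x,y)=\frac{|F(y)|}{\pi\Gamma(\alpha)}\,\re\int_0^\infty\frac{t^{\alpha-1}\,dt}{F(x+it)\,\big(t+i(y-x)\big)} .
\end{align}
We write $G_Jf(x)=\int_JG_J(x,y)f(y)dy$ and $\tau_J=\inf\{t\geq0:X_t\notin J\}$.

\begin{thm}\label{mr2}
Let $\vp$ satisfy (\ref{hyp}). For each $x\in\rr$, $\MP(1,\vp)$ has a solution started at $x$, whose law $\PP_x$ is unique. The family $(\PP_x)_{x\in\rr}$ is strong Markov and weakly continuous. For every bounded open interval $J$, every $x\in J$ and every Borel $f\geq0$,
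\begin{align}\label{occ}
\E_x\Big[\int_0^{\tau_J}f(X_t)dt\Big]=G_Jf(x).
\end{align}
\end{thm}

\begin{prop}\label{twosided}
There is $\eta\in(0,1/4]$, depending only on $\alpha$ and $\gamma$, with the following property. If $J=(x_0-\ell,x_0+\ell)$ with $\ell\leq1$, then for all $x$ and a.e. $y$ in $[x_0-\eta\ell,x_0+\eta\ell]$,
$$
G_J(x,y)\asymp k_\ell(x,y)w(y).
$$
\end{prop}

\subsection{Comments}
The monotone case has to be excluded. If $Z$ is a stable subordinator and $\sigma=\indiq_{[0,\infty)}-\indiq_{(-\infty,0)}$, both $Z$ and $-Z$ solve (\ref{sde}) from $0$.

\vip

When $Z$ is symmetric, $w=1$. The kernel $k$ is then bounded, logarithmic or of Riesz type according to whether $\alpha>1$, $\alpha=1$ or $\alpha<1$. We recover the criterion of \cite{z} in the first case and a capacitary form of that of \cite{bdk} in the third. When $\alpha>1$ and $\rho\neq1/2$, Corollary \ref{power} shows that the test on $|\sigma|^{-\alpha}$ alone fails in both directions.

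\vip

The two exponents $\beta$ defined by an arccosine in \cite[Lemmas 3 and 7]{f} are equal to $2\alpha(1-\rho)-1$ and $2\alpha\rho-1$ respectively. To see this, insert the ratio of the two densities (\ref{jumps}) into the trigonometric equations solved there. The H\"older indices of \cite[Theorems 4 and 8]{f} thus correspond to the last two lines of our table, and below them even uniqueness in law can fail. Apart from this necessary condition we say nothing on pathwise uniqueness, and we do not treat a general drift term.

\vip

If $\vp$ is smooth and $\gamma<2-\alpha$, one can move the path of integration in (\ref{green}) onto the real axis. This gives, for $a<x<y<b$,
$$
G_J(x,y)=\frac{|F(y)|}{\pi\Gamma(\alpha)}\int_a^x\frac{(x-v)^{\alpha-1}\sin(\pi\alpha/2+\vp(v))}{(y-v)\,|F(v)|}dv .
$$
For constant $\vp$, formulas for this Green function are due to Blumenthal-Getoor-Ray \cite{bgr} in the symmetric case, and to Kyprianou-Watson \cite{kw} and Profeta-Simon \cite{ps} in the skewed case.

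\vip

Several of our tools are borrowed. Equations mixing left and right fractional operators with regular coefficients are classically reduced to a Riemann-Hilbert problem, following Carleman, see \cite[\S30]{skm}. The weight $w$ and the inequality in Lemma \ref{smooth} are those of Helson-Szeg\H{o} \cite{hs}. Smoothing an occupation measure together with the coefficients is a standard device for diffusions, see Stroock-Varadhan \cite{sv}, and our existence proof follows Krylov \cite{kr}. The series in (\ref{IN}) is modelled on the Wiener criterion of Dal Maso-Mosco \cite{dm}. The final time change is the argument of \cite{es,z,bdk}, applied to the process of Theorem \ref{mr2} instead of $Z$.

\subsection{Plan of the paper}
Section \ref{kernel} shows that $G_J$ inverts $-L_\vp$, and Section \ref{est} contains the proof of Proposition \ref{twosided}. Both are purely analytic. Theorem \ref{mr2} is established in Section \ref{unit}. In Section \ref{wiener}, we give the probabilistic meaning of $I$ and check Proposition \ref{test}. Theorem \ref{mr1} and Corollary \ref{power} are deduced in Section \ref{general}.

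\section{Study of the kernel $G_J$}\label{kernel}

We fix $J=(a,b)$. Taking real and imaginary parts in (\ref{EF}), we get, for $t>0$,
\begin{align}\label{logE}
\log|E(x+it)|=\frac1\pi\int_a^b\frac{(x-v)\vp(v)}{(x-v)^2+t^2}dv,
\end{align}
and we see that $-\arg E$ is the Poisson integral of $\vp\indiq_J$. Hence $|\arg E|\leq\pi\gamma/2$, and $-\arg F$ is the Poisson integral of
$$
\bar\vp=-\frac{\pi\alpha}2\indiq_{(-\infty,a)}+\vp\indiq_J+\frac{\pi\alpha}2\indiq_{(b,\infty)}.
$$
On $\rr$, we have $F=|F|e^{-i\bar\vp}$ a.e., and $\log|E|$ is the Hilbert transform of $\vp\indiq_J$, see Garnett \cite[Chapter III]{g}. Also, $|E(z)|\asymp1$ when $\dist(z,J)\geq|J|/4$.

\begin{lem}\label{bounds}
Let $z=x+it\in\cc_+$.

(i) For $t'\geq t$, $(t/t')^\gamma\leq|E(x+it')|/|E(z)|\leq(t'/t)^\gamma$. Moreover $|E'(z)/E(z)|\leq\pi/(2t)$.

(ii) For $1\leq r<1/\gamma$, $\int_{x-t}^{x+t}|E(y)|^{\pm r}dy\leq C_r\,t\,|E(z)|^{\pm r}$.

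(iii) $|F(z)|\geq(|z-a||z-b|)^{(\alpha-\gamma)/2}t^\gamma\geq(|J|/2)^{(\alpha-\gamma)/2}t^{(\alpha+\gamma)/2}$.
\end{lem}

\begin{proof}
By (\ref{logE}), $|t\partial_t\log|E(z)||\leq\frac\gamma2\int_\rr2t^2|v|(v^2+t^2)^{-2}dv=\gamma$. Similarly, $|E'/E|\leq\frac\gamma2\int_\rr|z-v|^{-2}dv=\pi\gamma/(2t)$. This gives (i).

The argument of $E^{\pm r}$ is bounded by $\pi r\gamma/2<\pi/2$. Thus $\re E^{\pm r}$ is a positive harmonic function, larger than $\cos(\pi r\gamma/2)|E|^{\pm r}$. It dominates the Poisson integral of its boundary values, and the Poisson kernel is at least $1/(2\pi t)$ on $[x-t,x+t]$. This gives (ii).

Finally, (\ref{logE}) yields
$$
\big|\log|E(z)|\big|\leq\frac\gamma2\int_a^b\frac{|x-v|\,dv}{(x-v)^2+t^2}\leq\frac\gamma2\log\frac{|z-a||z-b|}{t^2}.
$$
Since $|z-a||z-b|\geq t|J|/2$, (iii) follows.
\end{proof}

By (iii), the integral in (\ref{green}) converges absolutely when $y\neq x$. For such $x$ and $y$, introduce
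\begin{align}\label{Theta}
\Theta(z)=\frac{(-i(z-x))^\alpha}{F(z)(y-z)},\qquad z\in\cc_+.
\end{align}
Then, for every $\vartheta\in(0,\pi)$,
\begin{align}\label{ray}
G_J(x,y)=\frac{|F(y)|}{\pi\Gamma(\alpha)}\int_0^\infty\im\Theta(x+re^{i\vartheta})\frac{dr}r .
\end{align}
Indeed, this is (\ref{green}) when $\vartheta=\pi/2$. The integral does not depend on $\vartheta$ by Cauchy's theorem, because $\Theta=O(1/|z|)$ at infinity and $\Theta=O(|z-x|^{(\alpha-\gamma)/2})$ as $z\to x$ non-tangentially.

\vip

We fix once and for all $p$ such that $0<1/p<\min(\gamma,1-\gamma)$. Its conjugate exponent satisfies $p'<1/\gamma$. For an integrable function $h$, we put
$$
\cC h(z)=\frac1\pi\int_\rr\frac{h(y)\,dy}{-i(z-y)},\qquad z\in\cc_+.
$$
When $h$ is real, $\re\cC h$ is its Poisson integral.

\begin{lem}\label{pot}
Let $K\subset J$ be compact and let $f\in L^p$ be real and vanish outside $K$. Set $u=G_Jf$ and $W=\cC(|F|f)/F$.

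(i) The function $u$ is continuous on $\rr$ and vanishes outside $J$. Moreover $\|u\|_\infty\leq C\|f\|_p$, where $C$ depends only on $\alpha,\gamma,J,K$.

(ii) $\cD u=W$ in $\cc_+$.

(iii) Assume that $f$ is bounded, and that $\vp_n$ satisfy (\ref{hyp}) and tend to $\vp$ a.e. Then the corresponding functions $u_n$ tend to $u$ uniformly.
\end{lem}

\begin{proof}
In this proof, constants may depend on $J$ and $K$, but not on $\vp$.

\vip

{\it Step 1.} We show that for $z=x+it\in\cc_+$,
\begin{align}\label{Wbound}
\frac1{|F(z)|}\int_K\frac{|F(y)f(y)|}{|z-y|}dy\leq C\|f\|_p\big(1+t^{-(\alpha+\gamma)/2}\big)(1+|z|)^{-1-\alpha}.
\end{align}
Lemma \ref{bounds}-(ii), used with $t=|J|$, shows that $\int_J(|E|^{p'}+|E|^{-p'})\leq C$. Hence $\int_K|Ff|\leq C\|f\|_p$. Put $d=\dist(K,\partial J)$. If $\dist(z,K)\geq d/2$, (\ref{Wbound}) follows from Lemma \ref{bounds}-(iii) and from $|F(z)|\asymp|z|^\alpha$ at infinity.

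If $\dist(z,K)<d/2$, then $|F(z)|\geq c|E(z)|$. Let $t_n=2^nt$, where $n\geq0$ runs over the integers such that $t_n\leq4|J|$. By H\"older's inequality and Lemma \ref{bounds}-(ii),(i),
\begin{align*}
\int_K\frac{|E(y)f(y)|}{|z-y|}dy&\leq C\sum_n\frac1{t_n}\int_{x-t_n}^{x+t_n}|Ef|
\leq C\|f\|_p\sum_nt_n^{-1/p}|E(x+it_n)|\\
&\leq C\|f\|_p|E(z)|t^{-\gamma}\sum_nt_n^{\gamma-1/p}\leq C\|f\|_p|E(z)|t^{-\gamma}.
\end{align*}
Since $\gamma\leq(\alpha+\gamma)/2$, (\ref{Wbound}) is proved.

\vip

{\it Step 2.} As $(\alpha+\gamma)/2<\alpha$, (\ref{Wbound}) shows that
$$
U(z)=\frac1{\Gamma(\alpha)}\int_0^\infty t^{\alpha-1}W(z+it)dt
$$
is holomorphic in $\cc_+$, continuous up to $\rr$, bounded by $C\|f\|_p$, and tends to $0$ at infinity. By Fubini's theorem, $u=\re U$ on $\rr$.

If $x<a$, then $\Theta$ is continuous up to $(-\infty,x]$ and real on this half-line, since $\bar\vp=-\pi\alpha/2$ there. We may thus take $\vartheta=\pi$ in (\ref{ray}), and $G_J(x,y)=0$. If $x>b$, we take $\vartheta=0$ in the same way. Hence $u=0$ outside $\bar J$, and also at $a$ and $b$ by continuity. This proves (i).

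\vip

{\it Step 3.} The bounded harmonic function $\re U$ is the Poisson integral of $u$. Both $U$ and $\cC u$ vanish at infinity, so that $U=\cC u$. Next, $\alpha\int_0^\infty t^{\alpha-1}(\zeta+t)^{-1-\alpha}dt=1/\zeta$ when $\re\zeta>0$. Therefore, by (\ref{D}),
$$
\cC u(z)=\frac1{\Gamma(\alpha)}\int_0^\infty t^{\alpha-1}\cD u(z+it)dt.
$$
The function $v(t)=(W-\cD u)(it)$ is $O(t^{-1-\alpha})$ at infinity, and we have shown that $\int_r^\infty(t-r)^{\alpha-1}v(t)dt=0$ for all $r>0$. Differentiating once if $\alpha>1$, we get the same identity with an exponent $\alpha'\in(0,1]$ in place of $\alpha$. If $\alpha'<1$, we integrate it against $(r-r_0)^{-\alpha'}dr$ on $(r_0,\infty)$. In all cases $\int_{r_0}^\infty v=0$ for every $r_0>0$. Thus $v=0$, and (ii) follows by analytic continuation.

\vip

{\it Step 4.} In the setting of (iii), $F_n\to F$ locally uniformly in $\cc_+$. The Hilbert transform is continuous on $L^2$, so that $|F_n|\to|F|$ in measure on $J$. This sequence is bounded in $L^{p'}(J)$, hence converges in $L^1(J)$. Consequently $W_n\to W$ locally uniformly in $\cc_+$. The bound (\ref{Wbound}) is uniform in $n$, and we conclude that $U_n\to U$ uniformly.
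\end{proof}

\begin{lem}\label{smooth}
In Lemma \ref{pot}, assume that $\vp\in C^\infty(\rr)$ and that $f$ is smooth. Then $W$ is continuous on $\cc_+\cup J$, and
$$
\re\big(e^{-i\vp}W\big)=f\quad\hbox{on }J,\qquad\int_K|W(y)|dy\leq C\|f\|_\infty,
$$
where $C$ depends only on $\alpha,\gamma,J,K$.
\end{lem}

\begin{proof}
The functions $E^{\pm1}$ are now continuous on $\overline{\cc_+}\setminus\{a,b\}$ and smooth on $J$. They are $O(|z-a|^{-\gamma/2})$ near $a$ and $O(|z-b|^{-\gamma/2})$ near $b$. Thus $h=|F|f$ belongs to $C_c^\infty(J)$, and $\cC h$ is continuous up to $\rr$, where it equals $h+i\tilde h$ for some real function $\tilde h$. On $J$ we have $e^{-i\vp}W=(h+i\tilde h)/|F|$, which gives the first claim.

Since $(\cC h)^2/E=O(|z|^{-2})$ at infinity, its integral over $\rr$ vanishes. Taking the real part, with $\psi=\vp\indiq_J$,
$$
\int_\rr\big[(h^2-\tilde h^2)\cos\psi-2h\tilde h\sin\psi\big]\frac{dy}{|E|}=0.
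$$
Hence $\cos(\pi\gamma/2)\|\tilde h\|^2\leq\|h\|^2+2\|h\|\|\tilde h\|$, for the norm of $L^2(dy/|E|)$. It follows that
$$
\int_\rr\frac{|\cC h|^2}{|E|}\leq C\int_\rr\frac{h^2}{|E|}\leq C\|f\|_\infty^2\int_J|E|\leq C\|f\|_\infty^2 .
$$
On $K$ we have $|W|\leq C|\cC h|/|E|$, and $\int_K|E|^{-1}\leq C$. The Cauchy-Schwarz inequality completes the proof.
\end{proof}

\section{Two-sided estimates}\label{est}

We first collect some elementary bounds. For $r,r'\in(0,1]$,
\begin{align}\label{H}
\begin{split}
|H_r\vp(x)-H_{r'}\vp(x)|&\leq\gamma|\log(r/r')|,\\
|H_r\vp(x)-H_r\vp(y)|&\leq C\quad\hbox{if }|x-y|\leq2r.
\end{split}
\end{align}
The second bound holds because $v\mapsto v^{-1}\indiq_{\{r<|v|<1\}}$ has total variation at most $C/r$. We deduce that if $0<|x-y|\leq\ell/2$, then
\begin{align}\label{kprop}
\begin{split}
&k_\ell(x,y)\asymp k_\ell(y,x),\qquad k_\ell(x,y)\geq c|x-y|^{\alpha-1}e^{-H_{|x-y|}\vp(x)},\\
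&k_\ell(x,y')\leq Ck_\ell(x,y)\quad\hbox{whenever }|x-y|/2\leq|x-y'|\leq\ell .
\end{split}
\end{align}

Next, let $J=(x_0-\ell,x_0+\ell)$ with $\ell\leq1$. The $L^1$ norm of $v\mapsto v/(v^2+t^2)-v^{-1}\indiq_{\{|v|>t\}}$ is finite and does not depend on $t$. Thus (\ref{logE}) and (\ref{H}) give, for $0<t\leq\ell$, all $x$ and a.e. $y$ at distance at most $\ell/2$ from $x_0$,
\begin{align}\label{Ew}
|E(x+it)|\asymp e^{H_t\vp(x)-H_\ell\vp(x_0)},\qquad|E(y)|\asymp w(y)e^{-H_\ell\vp(x_0)}.
\end{align}
With $x_0=x$ and $\ell=1$, Lemma \ref{bounds}-(ii) then shows that
\begin{align}\label{wavg}
\int_{x-r}^{x+r}w(y)^{\pm1}dy\leq Cre^{\pm H_r\vp(x)},\qquad0<r\leq1/2.
\end{align}

\begin{proof}[Proof of Proposition \ref{twosided}]
The main point is the estimate
\begin{align}\label{GQ}
G_J(x,y)\asymp|E(y)|\int_0^\ell\frac{t^{\alpha-1}\,dt}{(t+|x-y|)\,|E(x+it)|}.
\end{align}
Both sides transform in the same way under translations and dilations, and under the reflection that replaces $\vp$ by $-\vp(-\cdot)$. To prove (\ref{GQ}), we may thus assume that $J=(-1,1)$ and $-\eta\leq x<y\leq\eta$.

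\vip

{\it Step 1.} We have $|F(y)|\asymp|E(y)|$. Moreover $|F(x+it)|\asymp|E(x+it)|$ for $t\leq1$, and $|F(x+it)|\asymp t^\alpha$ for $t\geq1/2$. The part $t\geq1$ of the integral in (\ref{green}) is therefore bounded, and the integral in (\ref{GQ}) is bounded below. This proves the upper bound in (\ref{GQ}).

\vip

{\it Step 2.} For the lower bound, we use (\ref{ray}) on a ray close to the half-line $(-\infty,x)$. Adding the arguments of the factors in (\ref{Theta}), we see that $\arg\Theta$ is the Poisson integral of the function $\chi$ given by
$$
\begin{array}{c|c|c|c|c}
(-\infty,-1)&(-1,x)&(x,y)&(y,1)&(1,\infty)\\ \hline
0&\vp+\pi\alpha/2&\vp-\pi\alpha/2&\pi+\vp-\pi\alpha/2&\pi
\end{array}
$$
Set $\e_0=\pi(\alpha-\gamma)/2>0$ and recall that $\alpha+\gamma\leq2$. We have $\chi\leq\pi$ everywhere and $\chi\leq\pi-\e_0$ on $(x,1)$. Also, $\chi\geq\e_0$ on $(-1,x)$, $\chi\geq-\pi$ on $(x,y)$, and $\chi\geq0$ elsewhere. Writing $\omega(z,\cdot)$ for the harmonic measure in $\cc_+$, we obtain
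$$
\e_0\,\omega(z,(-1,x))-\pi\,\omega(z,(x,y))\leq\arg\Theta(z)\leq\pi-\e_0\,\omega(z,(x,1)).
$$
Let $z=x+re^{i(\pi-\delta)}$ with $\delta\in(0,\pi/4]$, so that $\omega(z,(x,\infty))=\delta/\pi$.

Assume that $r\leq1/2$. Then $\re z+1\geq1/4$ and $\im z\leq\delta/2$, whence $\omega(z,(-\infty,-1))\leq2\delta/\pi$. Moreover $\omega(z,(x,1))\geq\omega(z,(x,x+r))\geq\sin\delta/(4\pi)$. Hence
$$
\e_0(1-3\delta/\pi)-\delta\leq\arg\Theta(z)\leq\pi-\e_0\sin\delta/(4\pi).
$$
We fix $\delta$ so small that the left-hand side is at least $\e_0/2$. Then $\im\Theta(z)\geq c|\Theta(z)|$.

Assume now that $r\geq1/2$. We have $|z-v|\geq r$ for $v\in(x,y)$ and $|z-v|\leq5r$ for $v\in(-1,x)$. Thus
$$
\pi\geq\arg\Theta(z)\geq\frac{\im z}{\pi r^2}\Big(\frac{3\e_0}{100}-2\pi\eta\Big).
$$
We fix $\eta\leq1/4$ so small that the last bracket is positive. Then $\im\Theta(z)\geq0$.

For $r\leq1/2$, we have $|y-z|\leq r+|x-y|$ and $|F(z)|\leq C|E(z)|\leq C|E(x+ir)|$, by the bound on $E'/E$ in Lemma \ref{bounds}-(i). Inserting all this in (\ref{ray}), we get the lower bound in (\ref{GQ}) with $\int_0^{1/2}$ in place of $\int_0^1$. These two integrals are comparable by Lemma \ref{bounds}-(i).

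\vip

{\it Step 3.} We return to a general $J$ and put $d=|x-y|\leq\ell/2$. By (\ref{GQ}) and (\ref{Ew}),
$$
G_J(x,y)\asymp w(y)\int_0^\ell\frac{t^{\alpha-1}}{t+d}e^{-H_t\vp(x)}dt .
$$
The integral over $(d,\ell)$ is comparable to $k_\ell(x,y)$. By (\ref{H}) and since $\gamma<\alpha$, the integral over $(0,d)$ is at most $Cd^{\alpha-1}e^{-H_d\vp(x)}$. This is at most $Ck_\ell(x,y)$ by (\ref{kprop}).
\end{proof}

\section{The case of unit speed}\label{unit}

Any solution to $\MP(1,\vp)$ started at $x$ satisfies
\begin{align}\label{apriori}
\PP\Big(\sup_{s\leq t}|X_s-x|\geq R\Big)\leq CtR^{-\alpha},\qquad\E[\tau_J]\leq C|J|^\alpha .
\end{align}
Both bounds follow from optional stopping. For the first one, use $v((\cdot-x)/R)$, where $v\in C_c^\infty((-1,1))$ and $v(0)=1$. Its image under $L_\vp$ is bounded by $CR^{-\alpha}$. For the second one, use $v\in C_c^\infty(\rr)$ with values in $[0,1]$, equal to $0$ on $J$ and to $1$ where $|J|\leq\dist(\cdot,J)\leq2|J|$. The two sines in (\ref{jumps}) are non-negative and add up to $2\sin(\pi\alpha/2)\cos\vp\geq c$, so that $L_\vp v\geq c|J|^{-\alpha}$ on $J$.

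We now show that every solution has the Green function (\ref{green}). No regularity of its occupation measure is assumed.

\begin{lem}\label{key}
Any solution to $\MP(1,\vp)$ started at $x\in J$ satisfies (\ref{occ}).
\end{lem}

\begin{proof}
Let $f\in C_c^\infty(J)$ and $u=G_Jf$. Consider an open interval $J'$ containing $x$, with closure in $J$, and a compact set $K\subset J$ containing the support of $f$ and a neighborhood of $\overline{J'}$. Fix $T>0$ and put $\tau=\tau_{J'}\wedge T$. Our first goal is to prove that
\begin{align}\label{dynkin}
u(x)-\E[u(X_\tau)]=\int fd\mu,\qquad\hbox{where }\mu(B)=\E\Big[\int_0^\tau\indiq_B(X_t)dt\Big].
\end{align}

{\it Step 1.} We build a smooth skewness adapted to $\mu$. Let $\psi_\e$ be an even, non-negative, smooth mollifier supported in $[-\e,\e]$. Put $\nu=e^{-i\vp}\mu$, $\nu_\e=\nu*\psi_\e$ and $\chi_\e=e^{-i\vp}*\psi_\e$, and fix $\delta>0$. The sector $\{|\arg z|\leq\pi\gamma/2\}$ is a convex cone, and $\re\chi_\e\geq\cos(\pi\gamma/2)$. We can thus write
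$$
\nu_\e+\delta\chi_\e=r_\e e^{-i\vp_\e},
$$
with $r_\e>0$, $\vp_\e$ smooth and $|\vp_\e|\leq\pi\gamma/2$. Let $g$ be the density of the absolutely continuous part of $\mu$. By Lebesgue's differentiation theorem, $\nu_\e+\delta\chi_\e\to(g+\delta)e^{-i\vp}$ a.e. as $\e\to0$. Hence $\vp_\e\to\vp$ a.e.

We also have $|\nu_\e|\leq\mu*\psi_\e$. By lower semicontinuity of the total variation, $\liminf\int|\nu_\e|\geq|\nu|(\rr)=\mu(\rr)$. Therefore $\mu*\psi_\e-|\nu_\e|\to0$ in $L^1$, and $\int f|\nu_\e|\to\int fd\mu$.

\vip

{\it Step 2.} Let $u_\e$ and $W_\e$ be the functions that Lemma \ref{pot} associates with $f$ and $\vp_\e$. Then $v_\e=u_\e*\psi_\e$ belongs to $C_c^\infty(\rr)$, and $\cD v_\e=W_\e*\psi_\e$ in $\cc_+$. For small $\e$, this identity extends to $J'$ by Lemma \ref{smooth}. Since $\mu$ is carried by $J'$, the martingale problem and (\ref{L}) give
\begin{align*}
v_\e(x)-\E[v_\e(X_\tau)]&=\re\int(W_\e*\psi_\e)d\nu=\re\int_KW_\e\nu_\e\,dy\\
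&=\int_Kr_\e\re\big(e^{-i\vp_\e}W_\e\big)dy-\delta\re\int_KW_\e\chi_\e\,dy.
\end{align*}
We have $|\chi_\e|\leq1$ and $|r_\e-|\nu_\e||\leq\delta$. By Lemma \ref{smooth}, the right-hand side equals $\int f|\nu_\e|$ up to an error at most $C\delta\|f\|_\infty$, with $C$ independent of $\e$ and $\delta$. By Lemma \ref{pot}-(iii), $v_\e\to u$ uniformly. Letting $\e\to0$ and then $\delta\to0$, we get (\ref{dynkin}).

\vip

{\it Step 3.} By (\ref{apriori}), we can let $T\to\infty$ in (\ref{dynkin}). We then let $J'$ increase to $J$. Solutions are quasi-left continuous \cite[Theorem 4.3.12]{ek}, so that $\tau_{J'}\to\tau_J$ a.s. Moreover $|u(X_{\tau_{J'}})|\leq\sup_{\rr\setminus J'}|u|$, which tends to $0$ by Lemma \ref{pot}-(i). This proves (\ref{occ}) for $f\in C_c^\infty(J)$. Since $G_J(x,\cdot)$ is locally integrable in $J$ by (\ref{Wbound}), it is the density of the occupation measure.
\end{proof}

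\begin{proof}[Proof of Theorem \ref{mr2}]
{\it Step 1.} Let $\vp_n$ satisfy (\ref{hyp}) and tend to $\vp$ a.e., let $x_n\to x$, and let $X^n$ solve $\MP(1,\vp_n)$ from $x_n$. We show that $(X^n)$ is tight and that any limit $X$ solves $\MP(1,\vp)$ from $x$.

Tightness follows from (\ref{apriori}) and from $\|L_{\vp_n}u\|_\infty\leq\|\cD u\|_\infty$, see \cite[Theorems 3.9.1 and 3.9.4]{ek}. Use Lemmas \ref{key} and \ref{pot}-(i) with $J=(-2R,2R)$ and $K=[-R,R]$, together with (\ref{apriori}). For $R$ large and any Borel $h:\rr\to[0,1]$, we find that
\begin{align}\label{krylov}
\E\Big[\int_0^Th(X^n_t)dt\Big]\leq C_R\|h\|_{L^p(K)}+CT^2R^{-\alpha}.
\end{align}
This bound passes to $X$ when $h$ is continuous, and then when $h$ is the indicator of an open set. Hence $X$ a.s. spends no time in any given Lebesgue-null set.

Take continuous functions $\tilde\vp_l$ satisfying (\ref{hyp}) and tending to $\vp$ a.e. By (\ref{krylov}) and dominated convergence,
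$$
\lim_{l\to\infty}\limsup_{n\to\infty}\E\Big[\int_0^T|\tilde\vp_l-\vp_n|(X^n_t)dt\Big]=0,\qquad
\lim_{l\to\infty}\E\Big[\int_0^T|\tilde\vp_l-\vp|(X_t)dt\Big]=0.
$$
Since $|L_\vp u-L_{\tilde\vp}u|\leq\|\cD u\|_\infty|\vp-\tilde\vp|$, we may replace the generators by $L_{\tilde\vp_l}$ in the martingale identities, let $n\to\infty$, and then let $l\to\infty$. This proves the claim.

\vip

{\it Step 2.} If $\vp$ is continuous, $L_\vp$ maps $C_c^\infty(\rr)$ into $C_0(\rr)$ and satisfies the positive maximum principle. A solution thus exists in the one-point compactification of $\rr$ \cite[Theorem 4.5.4]{ek}, and the proof of (\ref{apriori}) shows that it stays in $\rr$. Step 1 then gives existence for every $\vp$. In particular, by Lemma \ref{key} and (\ref{apriori}), $G_J$ is a bounded operator on the bounded Borel functions on $J$.

\vip

{\it Step 3.} Let $X$ be a solution with any initial law. Conditionally on $\cF_t$, the process $(X_{t+s})_{s\geq0}$ is a.s. a solution started at $X_t$. Hence, for $f$ bounded and Borel, Lemma \ref{key} gives
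$$
\E\Big[\int_t^{\tau_J}f(X_s)ds\,\Big|\,\cF_t\Big]=G_Jf(X_t)\quad\hbox{on }\{t<\tau_J\}.
$$
Put $R_\lambda f=\E[\int_0^{\tau_J}e^{-\lambda t}f(X_t)dt]$. By Fubini's theorem, $R_\lambda f+\lambda R_\lambda(G_Jf)=\E[G_Jf(X_0)]$. Thus, for small $\lambda>0$,
$$
R_\lambda f=\sum_{n\geq0}(-\lambda)^n\E[G_J^{n+1}f(X_0)].
$$
By analyticity, the law of $X_0$ determines $R_\lambda f$ for all $\lambda>0$. Letting $J$ increase to $\rr$, inverting the Laplace transform and using right-continuity, we see that it determines the law of each $X_t$.

For a martingale problem, this implies uniqueness in law \cite[Theorem 4.4.2]{ek}. Step 1 with $\vp_n=\vp$ now shows that $x\mapsto\PP_x$ is weakly continuous, hence measurable. The same theorem then gives the strong Markov property, with respect to the right-continuous filtration.
\end{proof}

\section{The Wiener test}\label{wiener}

From now on, $Y$ denotes the process of Theorem \ref{mr2}, and $\tau_J$ its exit time from $J$. By (\ref{occ}), it a.s. spends no time in any given Lebesgue-null set. We consider the clock
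$$
\Lambda_t=\int_0^t\frac{ds}{q(Y_s)}\in[0,\infty].
$$

\begin{lem}\label{clock}
If $x\in I$, then $\PP_x$-a.s., $\Lambda_t=\infty$ for all $t>0$. If $x\notin I$, then $\PP_x$-a.s., $\Lambda_t<\infty$ for some $t>0$.
\end{lem}

\begin{proof}By Blumenthal's law, the event $\{\Lambda_t=\infty\hbox{ for all }t>0\}$ has probability $0$ or $1$. We write $A_j=A_j(x)$ and $\kappa_j=\kappa_j(x)$. By (\ref{kprop}), $k(x,y)\asymp\kappa_j$ for $y\in A_j$.

\vip

{\it Step 1.} Assume that $x\notin I$. Let $J=(x-1,x+1)$ and let $j$ satisfy $2^{-j}\leq\eta$. Put
$$
h=\min(n,1/q)\indiq_{A_j},\qquad v(y)=\E_y\Big[\exp\Big(-\int_0^{\tau_J}h(Y_t)dt\Big)\Big].
$$
The Markov property gives $1-v=G_J(hv)$, so that $G_J(hv)\leq1$. By Proposition \ref{twosided}, $c\,hv$ is admissible in the definition of $\capa(A_j)$, for some constant $c\in(0,1]$. By Proposition \ref{twosided} again,
$$
1-v(x)=G_J(hv)(x)\leq C\kappa_j\int_{A_j}hvw\,dy\leq C\kappa_j\capa(A_j).
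$$
Let $B_j=\int_0^{\tau_J}(\indiq_{A_j}/q)(Y_t)dt$. Letting $n\to\infty$, we get $\E_x[1-e^{-B_j}]\leq C\kappa_j\capa(A_j)$. The function $1-e^{-b}$ is subadditive, so that for $j_0$ large,
$$
\E_x\Big[1-\exp\Big(-\sum_{j\geq j_0}B_j\Big)\Big]\leq C\sum_{j\geq j_0}\kappa_j\capa(A_j)<1 .
$$
Thus $\sum_{j\geq j_0}B_j<\infty$ with positive probability. Since $Y$ is right-continuous and spends no time at $x$, on this event $\Lambda_t<\infty$ for small $t$.

\vip

{\it Step 2.} Assume that $x\in I$. The series in (\ref{IN}) diverges along the even or along the odd integers. In what follows, $i$ and $j$ have that parity. For each $j$, choose $h_j$ supported in $A_j$, admissible for $\capa(A_j)$, with $\int h_jw\geq\capa(A_j)/2$.

Fix $\ell\in(0,1]$, $J=(x-\ell,x+\ell)$ and $j_0$ such that $2^{-j_0}\leq\eta\ell$. Put
$$
h=\sum_{j_0\leq j\leq n}h_j\leq\frac1q,\qquad S_n=\int k_\ell(x,y)h(y)w(y)dy<\infty .
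$$
For $y\in A_j$ and $j\geq j_0$, we have $k_\ell(x,y)\geq c_\ell\kappa_j$, with $c_\ell>0$ independent of $j$. Hence $S_n\to\infty$. By Proposition \ref{twosided}, $G_Jh(x)\asymp S_n$.

Let $y\in A_i$ and $y'\in A_j$, with $i,j\geq j_0$ and $i\neq j$. Then $|i-j|\geq2$, so that $|y-y'|\geq|x-y'|/2$. By (\ref{kprop}),
$$
k_\ell(y,y')\leq Ck_\ell(y',y)\leq Ck_\ell(y',x)\leq Ck_\ell(x,y').
$$
Moreover $\int k_\ell(y,y')h_i(y')w(y')dy'\leq1$ by admissibility. Therefore $G_Jh\leq C(1+S_n)$ on $\{h>0\}$. The variable $B=\int_0^{\tau_J}h(Y_t)dt$ thus satisfies, as soon as $S_n\geq1$,
$$
\E_x[B]\asymp S_n,\qquad\E_x[B^2]=2G_J(hG_Jh)(x)\leq CS_n^2 .
$$
By the Paley-Zygmund inequality, $\PP_x(B\geq cS_n)\geq c$, where $c>0$ depends neither on $n$ nor on $\ell$. Since $B\leq\Lambda_{\tau_J}$, we get $\PP_x(\Lambda_{\tau_J}=\infty)\geq c$. Finally, $\tau_J$ decreases a.s. to $0$ as $\ell\to0$, by (\ref{apriori}). Hence $\Lambda_t=\infty$ for all $t>0$ with probability at least $c$.
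\end{proof}

\begin{proof}[Proof of Proposition \ref{test}]
We keep the notation $A_j$, $\kappa_j$. Condition (\ref{int}) means that $\sum_{j\geq j_0}\kappa_jm(A_j)<\infty$ for some $j_0$. Also, $k\geq c$ on $\{|x-y|\leq1/2\}$, so that $\capa(A_j)\leq\min(C,m(A_j))$. Thus (\ref{int}) implies that $x\notin I$. By Fubini's theorem and (\ref{wavg}),
$$
\int_{x-1/2}^{x+1/2}k(x,y)w(y)dy\leq C\int_0^1r^{\alpha-1}dr<\infty .
$$
This proves (i).

Let $h=\min(n,1/q)$ and $M=\int_{A_j}hw\,dy$. We claim that in cases (ii) and (iii), for $j$ large,
\begin{align}\label{claim}
\int_{A_j}k(x',y)h(y)w(y)dy\leq C\kappa_jM\quad\hbox{for all }x'\in A_j,
\end{align}
where $C$ may depend on $C_0$. Then $h/(1+C\kappa_jM)$ is admissible. Letting $n\to\infty$, we get $\kappa_j\capa(A_j)\geq c\min(1,\kappa_jm(A_j))$. Hence $x\in I$ whenever (\ref{int}) fails.

If $\gamma<\alpha-1$, then $e^{-H_r\vp}\leq r^{-\gamma}$ shows that $k\asymp1$ on $\{|x-y|\leq1/2\}$. So (\ref{claim}) is clear, and (\ref{int}) says that $m$ is finite near $x$. This proves (ii).

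In case (iii), $h$ is comparable to a constant on $A_j$, and it suffices to check (\ref{claim}) with $h=1$. Put $d=2^{-j}$. In the definition of $k$, we separate $r\leq d$ and $r>d$. By Fubini's theorem, (\ref{wavg}) and (\ref{H}),
$$
\int_{A_j}k(x',y)w(y)dy\leq Cd^\alpha+C\kappa_j\int_{A_j}w.
$$
By the Cauchy-Schwarz inequality, (\ref{wavg}) and (\ref{kprop}),
$$
d^2\leq\int_{A_j}w^{-1}\int_{A_j}w\leq Cde^{-H_d\vp(x)}\int_{A_j}w\leq Cd^{2-\alpha}\kappa_j\int_{A_j}w .
$$
These two bounds give (\ref{claim}).
\end{proof}

\section{The general case}\label{general}

We first check that every solution is a time change of $Y$.

\begin{lem}\label{rep}
Let $X$ solve $\MP(q,\vp)$ from $x$ and put $T_t=\int_0^tq(X_s)ds$. On an enlarged probability space, there is a process $Y$ with law $\PP_x$ such that, for all $t\geq0$,
$$
X_t=Y_{T_t}\qquad\hbox{and}\qquad\Lambda_{T_t}=\int_0^t\indiq_{\{X_s\notin N\}}ds .
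$$
\end{lem}

\begin{proof}
For $u\in C_c^\infty(\rr)$, the martingale $M_t=u(X_t)-\int_0^tL_\vp u(X_s)dT_s$ has bracket $\int_0^t(L_\vp u^2-2uL_\vp u)(X_s)dT_s\leq C_uT_t$. It is therefore constant on the intervals where $T$ is constant, and it converges on $\{T_\infty<\infty\}$. Hence $X$ is constant on these intervals, and it has a limit $X_\infty$ in $\rr\cup\{\infty\}$ on $\{T_\infty<\infty\}$.

Let $S_r=\inf\{t:T_t>r\}$. As in (\ref{apriori}), $\PP(\sup_{t\leq S_r}|X_t-x|\geq R)\leq CrR^{-\alpha}$, so that $X_\infty$ is finite. Put $Y_r=X_{S_r}$. Then $X_t=Y_{T_t}$, and by optional stopping $Y$ solves $\MP(1,\vp)$ up to the time $T_\infty$. After $T_\infty$, we continue it according to $\PP_{X_\infty}$, as in \cite[Lemma 4.5.16]{ek}. The resulting process solves $\MP(1,\vp)$, so its law is $\PP_x$ by Theorem \ref{mr2}. The formula for $\Lambda_{T_t}$ is the substitution $r=T_s$.
\end{proof}

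\begin{proof}[Proof of Theorem \ref{mr1}]
We set $\zeta=\inf\{r:\Lambda_r=\infty\}$ and $\Lambda^{-1}_t=\inf\{r:\Lambda_r>t\}$. The process $\Lambda$ is left-continuous, and it is continuous and strictly increasing on $[0,\zeta)$.

\vip

{\it Step 1.} We check that $\Lambda_\infty=\infty$ a.s. By (\ref{apriori}), $\sup_{r\leq t}|Y_r-x|\leq Rt^{1/\alpha}$ with probability at least $1-CR^{-\alpha}$. By the growth condition on $q$, on this event $\int_{t/2}^tdr/q(Y_r)\geq c_R>0$ for all large $t$. This integral tends to $0$ on $\{\Lambda_\infty<\infty\}$. Thus $\PP_x(\Lambda_\infty<\infty)\leq CR^{-\alpha}$ for every $R$. In particular, $\Lambda^{-1}$ is finite and continuous.

\vip

{\it Step 2.} Let $x\in I$ and let $X$ be a solution started at $x$. By Lemma \ref{rep}, $\Lambda_{T_t}\leq t$, whence $T_t=0$ by Lemma \ref{clock}. So $X$ is constant and $tq(x)=T_t=0$. Existence from every point therefore implies that $I\subset N$.

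\vip

{\it Step 3.} Assume that $I\subset N$, and put $X_t=Y_{\Lambda^{-1}_t}$ under $\PP_x$. We have $q(Y_r)>0$ for a.e. $r<\zeta$. A substitution then shows that
\begin{align}\label{tc}
\Lambda^{-1}_t=\int_0^tq(X_s)ds
\end{align}
for $t<\Lambda_\zeta$. On the event $\{\Lambda_\zeta<\infty\}$, we have $\zeta<\infty$ by Step 1, and the clock is infinite immediately after $\zeta$. By the strong Markov property and Lemma \ref{clock}, $Y_\zeta\in I\subset N$ a.s. on this event. Thus for $t\geq\Lambda_\zeta$, we have $\Lambda^{-1}_t=\zeta$ and $q(X_t)=0$, and (\ref{tc}) remains true.

For $u\in C_c^\infty(\rr)$, (\ref{tc}) shows that $u(X_t)-\int_0^t(qL_\vp u)(X_s)ds$ is the martingale $u(Y_r)-\int_0^rL_\vp u(Y_s)ds$ taken at the stopping time $r=\Lambda_t^{-1}$. Since $qL_\vp u$ is bounded, the latter martingale is bounded up to this time, and optional stopping applies. Hence $X$ solves $\MP(q,\vp)$, and (i) is proved.

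\vip

{\it Step 4.} Assume that $I\subset N$ and that there is $x\in N\setminus I$. The constant process $x$ is a solution. The solution of Step 3 is not constant, because $\zeta>0$ by Lemma \ref{clock} and $Y$ spends no time at $x$. So uniqueness fails.

\vip

{\it Step 5.} Assume finally that $I=N$. By the strong Markov property and Lemma \ref{clock}, for any stopping time $S$, we have $\zeta\leq S$ a.s. on $\{S<\infty,\,Y_S\in N\}$. By the optional section theorem, a.s. $Y_r\notin N$ for all $r<\zeta$.

Let $X$ be any solution started at $x$, and let $Y$ and $T$ be as in Lemma \ref{rep}. Since $\Lambda_{T_t}\leq t$, we have $T_t\leq\zeta$. If $T_t<\zeta$, then $X_s=Y_{T_s}\notin N$ for all $s\leq t$. Hence $\Lambda_{T_t}=t$, that is, $T_t=\Lambda^{-1}_t$. If $T_t=\zeta$, then $\Lambda_\zeta\leq t$ and again $\Lambda^{-1}_t=\zeta=T_t$. Thus $X_t=Y_{\Lambda^{-1}_t}$ for all $t$, and the law of $X$ is determined by $\PP_x$. This completes the proof of (ii).
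\end{proof}

\begin{proof}[Proof of Corollary \ref{power}]
Here $N=\{0\}$, and $I\subset\{0\}$ by Proposition \ref{test}-(i). So solutions exist, and they are unique in law if and only if $0\in I$. Let $\lambda$ be equal to $0$, $\alpha(2\rho-1)$ and $-\alpha(2\rho-1)$ in the three cases respectively. Direct integration gives $H_r\vp(0)=\lambda\log r$ and $w(y)=|y|^\lambda$ for $0<|y|<1$. By Proposition \ref{test}-(iii), $0\in I$ if and only if
$$
\int_0^{1/2}\Big(\int_y^1r^{\alpha-2-\lambda}dr\Big)y^{\lambda-\alpha\theta}dy=\infty .
$$
This happens exactly when $\alpha\theta\geq\min(\alpha,1+\lambda)$.
\end{proof}

\end{document}
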